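\documentclass[reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\D}{\mathbb{D}}
\newcommand{\cD}{\overline{\mathbb{D}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\de}{\,\mathrm{d}}
\newcommand{\del}{\partial}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\abs}[1]{\left\lvert #1\right\rvert}
\newcommand{\bs}{\overline{\sigma}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\diam}{diam}

\title[Steklov eigenvalue, area and perimeter]{The first Steklov eigenvalue of planar domains with given area and perimeter}
\author{Claude}
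\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find all the inequalities relating the first Steklov eigenvalue, the perimeter and the area of a planar domain. Among domains of isoperimetric ratio $x>1$, the perimeter-normalised eigenvalue takes exactly the values in an interval $(0,F(x))$. The function $F$ is explicit, and it increases from Weinstock's constant $2\pi$ to Kokarev's constant $8\pi$. The upper bound follows from a sharp inequality for surfaces of genus zero, in terms of the length of one boundary component. Every maximising sequence homogenises to a disc with a perforated core, and we compute the limiting density of boundary. The proof uses a path of trial maps passing through a spherical cap continued by a catenoid.
\end{abstract}

\maketitle

\section{\bf Introduction}

In this paper, a planar domain is a bounded, connected open set $\Omega\subset\R^2$ whose boundary is Lipschitz. Its Steklov eigenvalues are the numbers $\sigma$ for which
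\[
\begin{cases}
\Delta u=0&\text{in }\Omega,\\
\del_n u=\sigma u&\text{on }\del\Omega
\end{cases}
\]
has a nonzero solution, $\del_n$ being the exterior normal derivative. We list them as
\[
0=\sigma_0(\Omega)<\sigma_1(\Omega)\le\sigma_2(\Omega)\le\dots\nearrow\infty .
\]
Up to dilations, the first eigenvalue, the perimeter $\abs{\del\Omega}$ and the area $\abs\Omega$ are described by the two numbers
\[
\bs(\Omega):=\sigma_1(\Omega)\abs{\del\Omega}
\qquad\text{and}\qquad
x(\Omega):=\frac{\abs{\del\Omega}}{\sqrt{4\pi\abs\Omega}}\ge1 .
\]
Weinstock \cite{Weinstock} proved that $\bs(\Omega)\le2\pi$ when $\Omega$ is simply connected. With no assumption on the topology, Brock \cite{Brock} and Kokarev \cite{Kokarev} proved respectively that
\begin{equation}\label{eq:known}
\bs(\Omega)\le 2\pi\,x(\Omega)
\qquad\text{and}\qquad
\bs(\Omega)\le 8\pi .
\end{equation}
The first bound is an equality for the disc, where $x=1$. Girouard, Karpukhin and Lagac\'e \cite{GKL} showed that the second one is sharp, and that it can only be approached as $x(\Omega)\to\infty$. Between these two ends, the optimal bound does not seem to have been known for any $x>1$. We determine it for all of them.

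\subsection{Caps and catenoids: heuristics}
This subsection only explains where the answer comes from, and the proofs do not rely on it.

Suppose that the area is $\pi$ and that the perimeter is $2\pi x$. Enclosing the area takes a length of at least $2\pi$. The remaining length can be spent on a large number of very small holes, which remove almost no area. In the limit, the length measure of such a perforated disc becomes $\de s+\beta\de A$. Here $\de s$ is arclength on the unit circle, and $\beta\ge0$ is a density of mass $2\pi(x-1)$ that we are free to choose.

Adding mass lowers the eigenvalue least where the eigenfunctions are smallest. At an optimal density, one therefore expects first eigenfunctions forming a map $U$ into $\R^3$ with $\abs U\ge1$, and with $\abs U=1$ on the support of $\beta$. Away from this support, $U$ is harmonic. In other words, $U$ is a harmonic map constrained to avoid the open unit ball. If it is rotationally symmetric, its image consists of a cap of the unit sphere and of the catenoid that leaves the cap tangentially. The Steklov condition stops the catenoid where it meets a concentric sphere at a right angle.

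\subsection{The sharp inequality}
For $b>0$, let $a=a(b)$ be the unique real number such that
\begin{equation}\label{eq:ab}
a+\sinh a\cosh a=b-\coth b .
\end{equation}
Both sides of \eqref{eq:ab} are increasing bijections onto $\R$, so $a$ increases from $-\infty$ to $\infty$ with $b$. It follows that
\begin{equation}\label{eq:x}
x=1+\frac{2(1-\tanh a)}{\tanh b}
\end{equation}
is a decreasing bijection from $b\in(0,\infty)$ onto $x\in(1,\infty)$. We define
\begin{equation}\label{eq:F}
F(x):=2\pi\tanh b+4\pi(1-\tanh a)=2\pi x\tanh b,\qquad F(1):=2\pi .
\end{equation}
The function $F$ is an increasing homeomorphism from $[1,\infty)$ onto $[2\pi,8\pi)$, see Lemma~\ref{lem:F}. We can now state the main result.

\begin{theorem}\label{thm:main}
Every planar domain $\Omega$ other than a disc satisfies
\[
\bs(\Omega)<F(x(\Omega)).
\]
Conversely, if $x>1$ and $0<y<F(x)$, there is a planar domain $\Omega$ with smooth boundary such that $x(\Omega)=x$ and $\bs(\Omega)=y$.
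\end{theorem}

This describes the whole Blaschke--Santal\'o diagram of the three quantities $\sigma_1$, $\abs{\del\Omega}$ and $\abs\Omega$. In particular, for every $x>1$ the supremum of $\bs$ at isoperimetric ratio $x$ is $F(x)$, and no domain attains it.

\begin{remark}
For $x>1$, the number $F(x)$ is strictly smaller than both bounds in \eqref{eq:known}. Lemma~\ref{lem:F} gives
\begin{align}
F(x)&=2\pi x\Big(1-\exp\Big(-\frac{2+o(1)}{x-1}\Big)\Big)&&\text{as }x\to1,\label{eq:small}\\
F(x)&=8\pi-\frac{16\pi}{x^2}\Big(\log x-\frac12\Big)+O\Big(\frac{\log^2x}{x^3}\Big)&&\text{as }x\to\infty.\label{eq:large}
\end{align}
Thus Brock's bound is optimal to infinite order at $x=1$. When the cap is a hemisphere, that is when $a=0$, the catenoidal part is half of the critical catenoid of Fraser and Schoen \cite{FS11}. This happens at $x\approx3.40$, where $F(x)\approx5.67\pi$.
\end{remark}

Theorem~\ref{thm:main} solves the maximisation problem for every normalisation lying between those of Brock and Weinstock.

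\begin{cor}\label{cor:mixed}
Let $0<\alpha\le1$. As $\Omega$ ranges over planar domains,
\[
\sup_\Omega\ \sigma_1(\Omega)\abs{\del\Omega}^{\alpha}\abs\Omega^{\frac{1-\alpha}2}
=(4\pi)^{\frac{\alpha-1}2}\,\sup_{x\ge1}\,x^{\alpha-1}F(x),
\]
and there is no maximising domain.
\end{cor}

\subsection{Marked boundary components and maximising sequences}
The area enters the proof only through the length of the outer boundary. What we prove is in fact a statement about surfaces, for which we also write $\bs(S)=\sigma_1(S)\abs{\del S}$.

\begin{theorem}\label{thm:surface}
Let $S$ be a compact, connected, orientable Riemannian surface of genus $\gamma$ with smooth boundary, and let $\Gamma$ be the union of $p\ge1$ components of $\del S$. Then
\begin{equation}\label{eq:surface}
\bs(S)\le(\gamma+p)\,F\Big(\frac{\abs{\del S}}{\abs\Gamma}\Big),
\end{equation}
and the inequality is strict if $\Gamma\ne\del S$. The same holds, with $\gamma+p=1$, when $S$ is a planar domain and $\Gamma$ is its outer boundary. For $\gamma=0$ and $p=1$, the bound is sharp for every value of $\abs{\del S}/\abs\Gamma$.
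\end{theorem}

For $\Gamma=\del S$, this is the bound $2\pi(\gamma+p)$ of Fraser and Schoen \cite{FS11}. For $p=1$, it strengthens Kokarev's bound $8\pi(\gamma+1)$. We make no claim of sharpness when $\gamma+p>1$. The outer boundary of a planar domain has length at least twice the diameter, which gives the following.

\begin{cor}\label{cor:diam}
Every planar domain satisfies
\[
\bs(\Omega)\le F\Big(\frac{\abs{\del\Omega}}{2\diam\Omega}\Big).
\]
\end{cor}

Our last result shows that the limit described in the heuristics is the only way to approach the supremum. Let $\D$ be the unit disc. Given $x>1$, with $a$ and $b$ as in \eqref{eq:ab} and \eqref{eq:x}, set
\begin{equation}\label{eq:beta}
\sigma:=\tanh b,\quad\rho:=e^{a-b},\quad\kappa:=e^{2a-b},\quad
\beta(z):=\frac{8\kappa^2}{\sigma(\kappa^2+\abs z^2)^2}\,\mathbf 1_{\{\abs z<\rho\}} .
\end{equation}
We will see that $\rho<1$. Let $\mu_x$ be the measure on $\cD$ defined by
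\[
\mu_x:=\de s|_{\del\D}+\beta\de A .
\]

\begin{theorem}\label{thm:limit}
Let $x>1$, and let $\Omega_n$ be planar domains of area $\pi$ and perimeter $2\pi x$ such that $\bs(\Omega_n)\to F(x)$. After suitable translations, the length measures of $\del\Omega_n$ converge weakly to $\mu_x$.
\end{theorem}

\subsection{Discussion}
The surveys \cite{GP,CGGS} give an account of isoperimetric problems for Steklov eigenvalues. Perforations whose total boundary measure stays finite were analysed by Girouard, Henrot and Lagac\'e \cite{GHL}, who showed that the holes contribute a mass term in the interior. Nonconstant densities were then obtained in \cite{GL,GKL}. We use this construction for the lower bound. Since we need to keep the mass of the outer circle and to prescribe the isoperimetric ratio exactly, we include a short proof of the required convergence.

The closest earlier upper bounds are those of \cite{GKL}. There, the deficit $8\pi-\bs$ in genus zero is bounded from below in terms of the relative length of the longest boundary component, and also in terms of the ratio of perimeter to diameter. These lower bounds decay exponentially. Theorem~\ref{thm:surface} gives the optimal form of the first one, and by \eqref{eq:large} the deficit decays only like $x^{-2}\log x$. Corollary~\ref{cor:diam} makes the same improvement to the second one. When the number $N$ of boundary components is prescribed instead, Karpukhin and Stern \cite{KS2} showed that the smallest deficit has order $N^{-1}\log N$. That is a different constraint, and Theorem~\ref{thm:surface} does not recover their estimate.

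Normalisations involving both perimeter and volume are discussed by Karpukhin and M\'etras \cite{KM}. Vinokurov \cite{Vinokurov} recently found the analogue of the constant $8\pi$ for domains in $\R^d$ with $d\ge7$. The Blaschke--Santal\'o diagram of the normalised Steklov and Neumann eigenvalues was studied by Henrot and Michetti \cite{HM}.

Several ingredients of our upper bound are classical. Conformal transplantation to the disc is the method of \cite{Weinstock}, and centring by M\"obius transformations is that of Hersch \cite{Hersch}. Working with eigenvalues of measures follows \cite{Kokarev}. The relation between extremal eigenvalues and minimal surfaces, on which the heuristics rest, goes back to Nadirashvili \cite{Nadirashvili} and to Fraser and Schoen \cite{FS16}. Bounding an eigenvalue by the largest energy in a family of maps is the point of view of \cite{KS1}. The new ingredients are the obstacle problem with a boundary term and an explicit optimal family for it.

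Our method is limited to the first eigenvalue. We do not know whether $\sigma_k(S)\abs{\del S}\le kF(\abs{\del S}/\abs\Gamma)$ holds for $k\ge2$ when $\gamma=0$ and $p=1$.

\subsection{Outline of the argument and plan of the paper}
Section~\ref{sec:notation} introduces a class of measures on the disc, together with the model map $U$ made of a cap and a catenoid.

To use a map into $\R^3$ as a trial function, its three components must have mean zero. The M\"obius transformations of the disc supply only two parameters for this purpose. In Section~\ref{sec:path} we supply the third one. We construct a path of maps through $U$, leading from the northern hemisphere to the far south, along which a penalised energy is largest at $U$. This is the main step of the paper.

In Section~\ref{sec:upper} we deduce a sharp inequality for measures on the disc, with its equality case, and from it the upper bounds. Section~\ref{sec:homogenisation} constructs the perforated discs. It then completes the proofs of Theorems~\ref{thm:main} and~\ref{thm:surface}, and proves Corollary~\ref{cor:mixed} and Theorem~\ref{thm:limit}.

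The letter $C$ stands for positive constants, which may depend on $x$ and may differ between occurrences.

\section{\bf Notation and the model map}\label{sec:notation}

We identify $\R^2$ with $\mathbb C$. Unless stated otherwise, $x>1$ is fixed and the numbers $a,b,\sigma$ are those attached to it by \eqref{eq:ab}, \eqref{eq:x} and \eqref{eq:beta}. Thus $F(x)=2\pi\sigma x$. We also write
\[
c:=\sech^2a,\qquad h:=a+\sinh a\cosh a=b-\coth b .
\]
Note that $a<b$. This is clear if $a<0$, and if $a\ge0$ then $a\le h<b$.

\subsection{Measures on the disc}
We use the variational characterisation of $\sigma_1$ in the form
\begin{equation}\label{eq:rayleigh}
\sigma_1(S)\int_{\del S}u^2\de s\le\int_S\abs{\nabla u}^2\de A
\qquad\text{for all }u\in H^1(S)\text{ with }\int_{\del S}u\de s=0 .
\end{equation}

\begin{defi}
A finite Borel measure $\nu\ge0$ on $\cD$ is \emph{admissible} if it has no atoms and
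\begin{equation}\label{eq:admissible}
\int_{\cD}\phi^2\de\nu\le\int_\D\abs{\nabla\phi}^2\de A
\end{equation}
for every Lipschitz function $\phi$ on $\cD$ with $\int\phi\de\nu=0$.
\end{defi}

For $w\in\D$, let $T_w(z)=(z+w)/(1+\bar wz)$. The Dirichlet energy is conformally invariant and $T_w$ preserves $\del\D$. Therefore the push-forward by $T_w$ preserves admissibility, the total mass and the mass of $\del\D$.

\subsection{Equivariant maps}
We call a Lipschitz map $W:\cD\to\R^3$ \emph{equivariant}, with \emph{profile} $(f,g)$, if
\[
W(e^{t+i\theta})=\big(f(t)\cos\theta,\ f(t)\sin\theta,\ g(t)\big),\qquad t\le0 .
\]
Its energy and its \emph{penalised energy} are
\begin{align*}
E(W)&:=\int_\D\abs{\nabla W}^2\de A=2\pi\int_{-\infty}^0\big(f'^2+f^2+g'^2\big)\de t,\\
J(W)&:=E(W)-2\pi\sigma\big(f(0)^2+g(0)^2-1\big).
\end{align*}
The map $W$ is harmonic where $f''=f$ and $g''=0$. On such an interval,
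\begin{equation}\label{eq:harmonic}
\tfrac12\big(f^2+g^2\big)''=(ff'+gg')'=f'^2+f^2+g'^2 .
\end{equation}
So $\abs W^2$ is convex in $t$ there, and the energy is a difference of boundary terms.

\subsection{The model map}
Define functions $f_*,g_*$ and $V$ on $\R$ by
\begin{equation}\label{eq:model}
(f_*,g_*,V)(t):=
\begin{cases}
\big(\sech(t-2a),\ -\tanh(t-2a),\ 2\sech^2(t-2a)\big)&\text{if }t\le a,\\
\big(c\cosh t,\ c(h-t),\ 0\big)&\text{if }t>a .
\end{cases}
\end{equation}
At $t=a$, both formulas give $(f_*,g_*)=(\sech a,\tanh a)$ and $(f_*',g_*')=(c\sinh a,-c)$. Hence $f_*$ and $g_*$ are of class $C^1$. We have $f_*>0$ and $g_*'<0$, and for $t\ne a$ differentiation gives
\begin{equation}\label{eq:ode}
f_*''=(1-V)f_*,\qquad g_*''=-Vg_*,\qquad f_*'^2+g_*'^2=f_*^2 .
\end{equation}
Since $g_*(b)=-c\coth b$, we also have
\begin{equation}\label{eq:robin}
f_*'(b)=\sigma f_*(b),\qquad g_*'(b)=\sigma g_*(b).
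\end{equation}
The function $f_*^2+g_*^2$ equals $1$ on $(-\infty,a]$. By \eqref{eq:harmonic} it is strictly convex on $[a,\infty)$, with zero derivative at $a$, so it is larger than $1$ on $(a,\infty)$.

The \emph{model map} $U$ is the equivariant map with profile $(f_*(t+b),g_*(t+b))$. On $\{\abs z\le\rho\}$ it is an inverse stereographic projection onto a cap, with energy
\[
2\pi\int_{-\infty}^aV\de t=4\pi(1-\tanh a).
\]
By \eqref{eq:harmonic} and \eqref{eq:robin}, its energy on the rest of the disc is $2\pi\sigma(f_*(b)^2+g_*(b)^2)$. Therefore
\begin{equation}\label{eq:JU}
\abs U\ge1\qquad\text{and}\qquad J(U)=4\pi(1-\tanh a)+2\pi\sigma=F(x).
\end{equation}

Set $\nu_x:=\sigma\mu_x$. In the coordinates $z=e^{t-b+i\theta}$, with $t\le b$, one has $\sigma\beta\de A=V\de t\de\theta$. It follows that
\begin{equation}\label{eq:mass}
\nu_x(\del\D)=2\pi\sigma,\qquad\nu_x(\cD)=F(x),\qquad\int_\D\beta\de A=2\pi(x-1).
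\end{equation}
Integrating by parts with \eqref{eq:ode} and \eqref{eq:robin}, we see that the components $U^1,U^2,U^3$ of $U$ satisfy
\begin{equation}\label{eq:weak}
\int_\D\nabla U^i\cdot\nabla\phi\de A=\int_{\cD}U^i\phi\de\nu_x\qquad\text{for every Lipschitz }\phi .
\end{equation}
The next lemma says that they are \emph{first} eigenfunctions.

\begin{lemma}\label{lem:admissible}
The measure $\nu_x$ is admissible.
\end{lemma}

\begin{proof}
For a Lipschitz function $\phi$ on $\cD$, written in the coordinates $z=e^{t-b+i\theta}$, let
\begin{align*}
Q(\phi)&:=\int_\D\abs{\nabla\phi}^2\de A-\int_{\cD}\phi^2\de\nu_x\\
&\phantom{:}=\int_0^{2\pi}\Big(\int_{-\infty}^b\big(\phi_t^2+\phi_\theta^2-V\phi^2\big)\de t-\sigma\phi(b,\theta)^2\Big)\de\theta .
\end{align*}
Write $\phi=\phi_0+\phi_1$, where $\phi_0(t)$ is the average of $\phi$ in $\theta$. Then $Q(\phi)=Q(\phi_0)+Q(\phi_1)$. If $y''=(m-V)y$ on an interval where $y$ does not vanish, then $\omega=y'/y$ satisfies
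\begin{equation}\label{eq:riccati}
u'^2+(m-V)u^2=(u'-\omega u)^2+(\omega u^2)'
\end{equation}
almost everywhere, for every Lipschitz function $u$.

We first apply \eqref{eq:riccati} with $m=1$, $y=f_*$ and $u=\phi_1(\cdot,\theta)$. Here $\abs\omega\le1$ and $\omega(b)=\sigma$, and $u\to0$ as $t\to-\infty$. Hence
\[
\int_{-\infty}^b\big(u'^2+(1-V)u^2\big)\de t\ge\sigma u(b)^2 .
\]
Together with Wirtinger's inequality in $\theta$, this gives $Q(\phi_1)\ge0$.

The function $g_*$ has exactly one zero $t_0$. It is simple, and $t_0<b$. Suppose that $\phi_0(t_0)=0$, and apply \eqref{eq:riccati} on each side of $t_0$ with $m=0$, $y=g_*$ and $u=\phi_0$. The term $\omega u^2$ tends to $0$ at $t_0$ and at $-\infty$, and it equals $\sigma u(b)^2$ at $b$. Hence $Q(\phi_0)\ge0$.

Finally, let $\int\phi\de\nu_x=0$ and put $k=\phi_0(t_0)$. By the above,
\[
0\le Q(\phi-k)=Q(\phi)-k^2\nu_x(\cD),
\]
so that $Q(\phi)\ge0$.
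\end{proof}

\subsection{The function $F$}

\begin{lemma}\label{lem:F}
The function $F$ is an increasing homeomorphism from $[1,\infty)$ onto $[2\pi,8\pi)$. It satisfies \eqref{eq:small} and \eqref{eq:large}.
\end{lemma}

\begin{proof}
Differentiating \eqref{eq:ab} gives $\mathrm da/\mathrm db=\frac12c\coth^2b$. Moreover,
\[
R^2:=f_*(b)^2+g_*(b)^2=c^2\cosh^2b\coth^2b
\]
is larger than $1$, because $b>a$. Thus
\[
\frac{\mathrm dF}{\mathrm db}=2\pi\sech^2b-2\pi c^2\coth^2b=2\pi(1-R^2)\sech^2b<0 .
\]
By \eqref{eq:F}, we have $F\to2\pi$ as $b\to\infty$ and $F\to8\pi$ as $b\to0$. Since $x$ decreases with $b$, the first assertion follows.

As $b\to\infty$, equation \eqref{eq:ab} gives $e^{2a}\sim4b$. Then $1-\tanh a\sim1/(2b)$ and $x-1\sim1/b$. Since $F(x)=2\pi x\tanh b$, this proves \eqref{eq:small}.

As $b\to0$, put $X=e^{-2a}$. Equation \eqref{eq:ab} reads $X+2\log X=4/\sigma+O(\sigma)$, so
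\[
X=\frac4\sigma-2\log\frac4\sigma+O\Big(\sigma\log\frac1\sigma\Big).
\]
Consequently
\[
F(x)=8\pi+2\pi\sigma-\frac{8\pi}{1+X}=8\pi-\pi\sigma^2\Big(\log\frac4\sigma-\frac12\Big)+O(\sigma^3\log^2\sigma).
\]
We substitute $\sigma=F(x)/(2\pi x)=\frac4x\big(1+O(x^{-2}\log x)\big)$ and obtain \eqref{eq:large}.
\end{proof}

\section{\bf Comparison maps}\label{sec:path}

We now place the model map on a path along which it maximises $J$. All the maps on the path stay outside the open unit ball.

\begin{prop}\label{prop:path}
For every $K>0$ there is a path $(W_\tau)_{0\le\tau\le1}$ of equivariant maps, continuous in the uniform norm, whose profiles $(f_\tau,g_\tau)$ have the following properties.
\begin{enumerate}
\item[(i)] For all $\tau$, one has $\abs{W_\tau}\ge1$, $f_\tau(0)>0$ and $J(W_\tau)\le F(x)$.
\item[(ii)] The third component of $W_0$ is positive on $\cD$. The third component of $W_1$ is at most $1$ on $\cD$, and at most $-K$ on $\del\D$.
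\item[(iii)] If $J(W_\tau)=F(x)$ and $W_\tau\ne U$, then $g_\tau$ is piecewise smooth and $g_\tau'$ has a jump at a point $t<0$ where $g_\tau(t)=0$.
\end{enumerate}
\end{prop}

\begin{proof}
The path is the concatenation of two arcs, which meet at $U$.

\medskip\noindent
\textbf{Step 1}: From the northern hemisphere to $U$.
For $q\le b$, consider the equivariant map with profile $(f_*(t+q),g_*(t+q))$. It is $z\mapsto U(e^{q-b}z)$, so it depends continuously on $q$, has norm at least $1$, and equals $U$ when $q=b$. Its third component is positive if $q<\min\{a,2a\}$, and we start the path at such a value of $q$.

Let $j(q)$ be the penalised energy of this map. We claim that $j'(q)>0$ for $q<b$. By the last identity in \eqref{eq:ode},
\[
j'(q)=4\pi\big(f_*^2-\sigma(f_*f_*'+g_*g_*')\big)(q).
\]
For $q\le a$, we have $f_*f_*'+g_*g_*'=0$ and the claim is clear. For $a<q<b$,
\[
j'(q)=4\pi c^2\cosh^2q\,\big(1-\sigma\psi(q)\big),\qquad\text{where}\quad\psi(q):=\frac{\sinh q\cosh q+q-h}{\cosh^2q}.
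\]
Using $b-h=\coth b$, one finds
\[
\psi(b)=\coth b=\frac1\sigma\qquad\text{and}\qquad\psi'(q)=\frac{2\big(1-(q-h)\tanh q\big)}{\cosh^2q}.
\]
If $0<q<b$, then $q-h<\coth b<\coth q$. If $a<q\le0$, then $h<a<q$, so $(q-h)\tanh q\le0$. In both cases $\psi'(q)>0$. Hence $\sigma\psi<1$ on $(a,b)$, which proves the claim. By \eqref{eq:JU}, we conclude that $j(q)<F(x)$ for all $q<b$.

\medskip\noindent
\textbf{Step 2}: From $U$ to the far south.
The construction depends on whether the cap extends below the equator.

\smallskip\noindent
\textbf{Case $a\ge0$.}
Here $a\le h<b$. The third component of $U$ is negative exactly for $-\coth b<t\le0$, where it equals $-c(\coth b+t)$. On this interval we multiply it by a factor $\lambda\ge1$, and we leave everything else unchanged. This does not decrease the norm of the map. The penalised energy changes by
\[
2\pi(\lambda^2-1)c^2\big(\coth b-\sigma\coth^2b\big)=0 .
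\]
The third component remains at most $1$. Its boundary value $-\lambda c\coth b$ is less than $-K$ for large $\lambda$, and we end the path there. For $\lambda>1$, its derivative jumps at the zero $t=-\coth b$, as required by (iii).

\smallskip\noindent
\textbf{Case $a<0$.}
Here $h<a$, which means that $b-a<\coth b$. We keep the cap and lengthen the harmonic part. For $b-a\le\ell<\coth b$, define a profile by $(f,g)(t)=(f_*,g_*)(t+\ell+a)$ for $t\le-\ell$, and by
\[
f(t)=\sech a\,\frac{\cosh(b+t)}{\cosh(b-\ell)},\qquad
g(t)=\tanh a\,\frac{\coth b+t}{\coth b-\ell}
\qquad\text{for }-\ell\le t\le0 .
\]
The two definitions agree at $t=-\ell$, and the corresponding map depends continuously on $\ell$. For $\ell=b-a$ this map is $U$, since $\coth b-b+a=-\sinh a\cosh a$. For every $\ell$, it is harmonic on $(-\ell,0)$ and satisfies $f'(0)=\sigma f(0)$ and $g'(0)=\sigma g(0)$.

Let $P(\ell)$ be the limit of $ff'+gg'$ as $t$ decreases to $-\ell$. Explicitly,
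\[
P(\ell)=\sech^2a\,\tanh(b-\ell)+\frac{\tanh^2a}{\coth b-\ell},
\]
and in particular $P(b-a)=0$. If $\ell>b-a$, then $b-\ell<a<0$ and $0<\coth b-\ell<-\sinh a\cosh a$. Therefore
\[
P'(\ell)=-\sech^2a\,\sech^2(b-\ell)+\frac{\tanh^2a}{(\coth b-\ell)^2}>-\sech^4a+\sech^4a=0 .
\]
Thus $P(\ell)>0$ for $\ell>b-a$. We use this twice.

First, $f^2+g^2$ is convex on $[-\ell,0]$ by \eqref{eq:harmonic}. It starts from the value $1$ with slope $2P(\ell)\ge0$, so the map has norm at least $1$.

Second, \eqref{eq:harmonic} shows that the energy of the harmonic part is
\[
2\pi\sigma\big(f(0)^2+g(0)^2\big)-2\pi P(\ell).
\]
Adding the energy of the cap, we find that the penalised energy is
\[
4\pi(1-\tanh a)+2\pi\sigma-2\pi P(\ell)=F(x)-2\pi P(\ell).
\]
This is less than $F(x)$ for $\ell>b-a$.

Finally, $g\le1$ everywhere, and $g(0)\to-\infty$ as $\ell\to\coth b$ because $\tanh a<0$. We end the path at a value of $\ell$ for which $g(0)\le-K$.

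\smallskip
In all the cases above, the first component of the profile is positive. This completes the verification of (i), (ii) and (iii).
\end{proof}

\section{\bf Upper bounds}\label{sec:upper}

\subsection{A sharp inequality for measures}

\begin{prop}\label{prop:disc}
Let $x>1$ and $\sigma=F(x)/(2\pi x)$. If $\nu$ is an admissible measure with $\nu(\del\D)\ge2\pi\sigma$, then
\[
\nu(\cD)\le F(x).
\]
Equality holds if and only if $\nu=(T_w)_*\nu_x$ for some $w\in\D$.
\end{prop}

\begin{proof}
Choose $K>\nu(\cD)/\nu(\del\D)$, and let $W_\tau$ be the path of Proposition~\ref{prop:path}.

\medskip\noindent
\textbf{Step 1}: Centring.
For $\abs w=1$, let $T_w$ be the constant map with value $w$. Define $B=(B_1,B_2,B_3):\cD\times[0,1]\to\R^3$ by
\[
B(w,\tau):=\int_{\cD}W_\tau\circ T_w\de\nu .
\]
If $w_n\to w$ in $\cD$, then $T_{w_n}(z)\to T_w(z)$ for every $z\in\cD$, except possibly $z=-w$. Since $\nu$ has no atoms, $B$ is continuous by dominated convergence.

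For $\abs w=1$, the vector $(B_1,B_2)=\nu(\cD)f_\tau(0)\,w$ is a positive multiple of $w$. Each $T_w$ maps $\del\D$ into itself, so Proposition~\ref{prop:path}(ii) gives
\[
B_3(w,0)>0\qquad\text{and}\qquad B_3(w,1)\le\nu(\cD)-K\nu(\del\D)<0
\]
for all $w\in\cD$. The field $(B_1,B_2,-B_3)$ therefore points strictly outwards on every face of the cylinder $\cD\times[0,1]$. By Brouwer's theorem, it vanishes at an interior point $(w,\tau)$. We replace $\nu$ by $(T_w)_*\nu$, which satisfies the same hypotheses, and write $W=W_\tau$. Then $\int W\de\nu=0$.

\medskip\noindent
\textbf{Step 2}: The inequality.
Let $R\ge1$ be the constant value of $\abs W$ on $\del\D$. We use that $\abs W\ge1$ on $\D$, and we apply \eqref{eq:admissible} to the three components of $W$. This yields
\begin{equation}\label{eq:chain}
\nu(\cD)+2\pi\sigma(R^2-1)\le\int_{\cD}\abs W^2\de\nu\le E(W).
\end{equation}
Hence $\nu(\cD)\le J(W)\le F(x)$.

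\medskip\noindent
\textbf{Step 3}: The case of equality.
By Lemma~\ref{lem:admissible} and \eqref{eq:mass}, the measures $(T_w)_*\nu_x$ satisfy the hypotheses and give equality.

Conversely, suppose that $\nu(\cD)=F(x)$. Then $J(W)=F(x)$, and equality holds throughout \eqref{eq:chain}. The quadratic form $\int\abs{\nabla\phi}^2\de A-\int\phi^2\de\nu$ is nonnegative on Lipschitz functions of $\nu$-mean zero, and it vanishes at each component $W^i$. It follows that
\begin{equation}\label{eq:EL}
\int_\D\nabla W^i\cdot\nabla\phi\de A=\int_{\cD}W^i\phi\de\nu
\end{equation}
for all such $\phi$. Since $\int W^i\de\nu=0$, this also holds for constants, and hence for every Lipschitz $\phi$.

Assume that $W\ne U$. By Proposition~\ref{prop:path}(iii), the measure $-\Delta W^3$ gives nonzero mass to a circle in $\D$ on which $W^3=0$. By \eqref{eq:EL}, this measure coincides with $W^3\nu$ in $\D$, and $W^3\nu$ gives no mass to that circle. This is a contradiction, so $W=U$.

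Comparing \eqref{eq:EL} with \eqref{eq:weak}, we obtain $U\nu=U\nu_x$ as vector-valued measures on $\cD$. As $U$ does not vanish, $\nu=\nu_x$. The original measure is therefore $(T_{-w})_*\nu_x$.
\end{proof}

\subsection{Transplantation to the disc}
We use the following theorem of Gabard \cite{Gabard}. A compact, connected, bordered Riemann surface of genus $\gamma$ with $p$ boundary components admits a proper holomorphic map onto $\cD$ of degree at most $\gamma+p$.

\begin{proof}[Proof of the inequalities in Theorem~\ref{thm:surface}]
Glue a disc to each component of $\del S\setminus\Gamma$ and extend the metric smoothly. This produces a surface $\widehat S\supset S$ of genus $\gamma$ with boundary $\Gamma$. Let $\Phi:\widehat S\to\cD$ be a proper holomorphic map, of degree $d\le\gamma+p$.

If $S$ is a planar domain, its boundary is a finite union of disjoint rectifiable Jordan curves, and $\Gamma$ is the outer one. We then let $\widehat S$ be the closed region bounded by $\Gamma$, and we let $\Phi$ be a Riemann map, so that $d=1$. By Carath\'eodory's theorem, $\Phi$ is a homeomorphism from $\widehat S$ onto $\cD$.

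In both cases, set
\[
\nu:=\frac{\sigma_1(S)}d\,\Phi_*\big(\de s|_{\del S}\big).
\]
This measure has no atoms, and it is carried by a set of area zero. If $\phi$ is Lipschitz on $\cD$, then $\phi\circ\Phi$ is continuous on $\widehat S$ and
\[
\int_S\abs{\nabla(\phi\circ\Phi)}^2\de A\le\int_{\widehat S}\abs{\nabla(\phi\circ\Phi)}^2\de A=d\int_\D\abs{\nabla\phi}^2\de A .
\]
By \eqref{eq:rayleigh}, the measure $\nu$ is admissible. Moreover,
\[
\nu(\cD)=\frac{\bs(S)}d\qquad\text{and}\qquad\frac{\nu(\cD)}{\nu(\del\D)}=\frac{\abs{\del S}}{\abs\Gamma}.
\]

Suppose first that $x:=\abs{\del S}/\abs\Gamma>1$, and assume that $\nu(\cD)\ge F(x)=2\pi\sigma x$. Then $\nu(\del\D)\ge2\pi\sigma$. Proposition~\ref{prop:disc} forces $\nu=(T_w)_*\nu_x$ for some $w$. This is impossible, since $\nu_x$ has a nonzero absolutely continuous part. Hence $\bs(S)<dF(x)$.

Suppose now that $\Gamma=\del S$, and assume that $\nu(\cD)=\nu(\del\D)>2\pi$. Then Proposition~\ref{prop:disc} applies for every $x>1$ and gives $\nu(\cD)\le F(x)$. Letting $x\to1$ leads to a contradiction. Hence $\bs(S)\le2\pi d=dF(1)$.
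\end{proof}

\begin{proof}[Proof of the inequality in Theorem~\ref{thm:main} and of Corollary~\ref{cor:diam}]
Let $\Gamma$ be the outer boundary of $\Omega$. The isoperimetric inequality gives $\abs\Gamma\ge\sqrt{4\pi\abs\Omega}$, strictly unless $\Omega$ is a disc. Since $F$ is strictly increasing, a domain other than a disc satisfies
\[
\bs(\Omega)\le F\Big(\frac{\abs{\del\Omega}}{\abs\Gamma}\Big)<F(x(\Omega)).
\]
Corollary~\ref{cor:diam} follows in the same way from $\abs\Gamma\ge2\diam\Omega$.
\end{proof}

\section{\bf Homogenisation and maximising sequences}\label{sec:homogenisation}

\subsection{Discs with a perforated core}
For $\eps>0$, let $Q_j$ be the closed squares of side $\eps$, parallel to the axes and centred at points $z_j\in\eps\Z^2$, that are contained in $\{\abs z<\rho\}$. Given $\eta\in[\frac12,2]$, let $B_j$ be the closed disc with centre $z_j$ and radius
\[
r_j:=\frac{\eta\,\eps^2\beta(z_j)}{2\pi},\qquad\text{and set}\qquad\Omega^{\eps,\eta}:=\D\setminus\bigcup_jB_j .
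\]
The density $\beta$ is bounded above and below on $\{\abs z<\rho\}$, so $C^{-1}\eps^2\le r_j\le C\eps^2$. For small $\eps$ we have $2r_j<\eps/2$, and $\Omega^{\eps,\eta}$ is a smooth planar domain. By \eqref{eq:mass},
\begin{equation}\label{eq:size}
\abs{\Omega^{\eps,\eta}}=\pi+O(\eps^2)\qquad\text{and}\qquad\abs{\del\Omega^{\eps,\eta}}=2\pi\big(1+\eta(x-1)\big)+o(1)
\end{equation}
as $\eps\to0$, uniformly in $\eta$.

\begin{lemma}\label{lem:trace}
Let $Q$ be a square of side $\eps$ centred at the origin, and let $0<r\le\eps/2$. For $v\in H^1(Q)$ with average $v_Q$,
\[
\frac1{2\pi r}\int_{\abs z=r}\abs{v-v_Q}^2\de s\le C\Big(1+\log\frac\eps r\Big)\int_Q\abs{\nabla v}^2\de A .
\]
\end{lemma}

\begin{proof}
The statement is invariant under dilations. For $r=\eps/2$, it follows from the trace and Poincar\'e inequalities. For smaller $r$ and smooth $v$, the Cauchy--Schwarz inequality along rays gives
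\[
\abs{v(re^{i\theta})-v(\tfrac\eps2e^{i\theta})}^2\le\log\frac\eps{2r}\int_r^{\eps/2}\abs{\nabla v(te^{i\theta})}^2\,t\de t .
\]
We integrate in $\theta$ and conclude by density.
\end{proof}

\begin{prop}\label{prop:homogenisation}
If $\eta_\eps\to1$ and $\Omega^\eps:=\Omega^{\eps,\eta_\eps}$, then $\bs(\Omega^\eps)\to F(x)$ as $\eps\to0$.
\end{prop}

\begin{proof}
By \eqref{eq:size}, we have $\abs{\del\Omega^\eps}\to2\pi x$ and $x(\Omega^\eps)\to x$. The upper bound of Section~\ref{sec:upper} therefore gives $\limsup\sigma_1(\Omega^\eps)\le\sigma$. It remains to prove that $\liminf\sigma_1(\Omega^\eps)\ge\sigma$. We work along a sequence realising this lower limit.

\medskip\noindent
\textbf{Step 1}: Extension.
Let $u_\eps$ be an eigenfunction for $\sigma_1(\Omega^\eps)$, so that $\int_{\del\Omega^\eps}u_\eps\de s=0$, normalised by $\int_{\del\Omega^\eps}u_\eps^2\de s=1$. A function in $H^1$ of the annulus $\{1<\abs z<2\}$ extends to the disc $\{\abs z<2\}$ with its Dirichlet energy multiplied by at most a fixed constant. To see this, subtract the mean, apply a bounded extension operator and use the Poincar\'e inequality. This property is invariant under dilations.

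Applying it around each hole, we extend $u_\eps$ to a function $v_\eps\in H^1(\D)$ with bounded energy. Since $\int_{\del\D}v_\eps^2\de s\le1$, the family $v_\eps$ is bounded in $H^1(\D)$. Along a subsequence, it converges to some $v$ weakly in $H^1(\D)$, and strongly in $L^2(\D)$ and in $L^2(\del\D)$. The area of the holes tends to zero, so $\mathbf 1_{\Omega^\eps}\nabla v_\eps$ converges weakly to $\nabla v$ in $L^2(\D)$. Hence
\begin{equation}\label{eq:lsc}
\int_\D\abs{\nabla v}^2\de A\le\liminf\sigma_1(\Omega^\eps).
\end{equation}

\medskip\noindent
\textbf{Step 2}: The boundary terms.
Let $m_j$ be the average of $v_\eps$ on $Q_j$. By Lemma~\ref{lem:trace} and the Poincar\'e inequality,
\[
\sum_j\int_{\del B_j}\abs{v_\eps-m_j}^2\de s\le C\eps^2\log\frac1\eps
\qquad\text{and}\qquad
\sum_j\int_{Q_j}\abs{v_\eps-m_j}^2\de A\le C\eps^2 .
\]
Let $\beta_\eps$ equal $\eta_\eps\beta(z_j)$ on $Q_j$, and zero outside the squares. Then $\abs{\del B_j}=\int_{Q_j}\beta_\eps\de A$, and $\beta_\eps\to\beta$ boundedly and almost everywhere. For $k=1,2$, it follows that
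\[
\sum_j\int_{\del B_j}v_\eps^k\de s=\sum_j\abs{\del B_j}m_j^k+o(1)=\int_\D v_\eps^k\,\beta_\eps\de A+o(1)\longrightarrow\int_\D v^k\beta\de A .
\]
Adding the contribution of the unit circle, we obtain $\int v\de\mu_x=0$ and $\int v^2\de\mu_x=1$.

\medskip\noindent
\textbf{Step 3}: Conclusion.
Since $\beta$ is bounded and the trace on $\del\D$ is continuous, inequality \eqref{eq:admissible} for $\nu_x=\sigma\mu_x$ extends by density to $H^1(\D)$. Thus Lemma~\ref{lem:admissible} gives $\int_\D\abs{\nabla v}^2\de A\ge\sigma$. In view of \eqref{eq:lsc}, the proof is complete.
\end{proof}

\subsection{Sharpness and the full diagram}

\begin{proof}[End of the proof of Theorem~\ref{thm:surface}]
Let $x>1$. By \eqref{eq:size}, we can choose $\eta_\eps\to1$ such that $\abs{\del\Omega^\eps}=2\pi x$ for small $\eps$. With $\Gamma=\del\D$, the ratio in \eqref{eq:surface} is then exactly $x$, and $\bs(\Omega^\eps)\to F(x)$ by Proposition~\ref{prop:homogenisation}. When the ratio is $1$, the disc gives equality.
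\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:main}]
Let $x>1$ and $0<y<F(x)$. By \eqref{eq:size} and the intermediate value theorem, we can choose $\eta_\eps\to1$ such that $x(\Omega^\eps)=x$ for small $\eps$. By Proposition~\ref{prop:homogenisation}, we have $\bs(\Omega^\eps)>y$ for small $\eps$.

Fix $\delta\in(0,1)$ such that
\[
\frac{2\pi x^2}{(x-1)\log(1/\delta)}<y .
\]
For $\lambda\in[\delta,1]$, let $\Omega^\eps_\lambda$ be obtained from $\Omega^\eps$ by moving the centre of each hole from $z_j$ to $\lambda z_j$, without changing its radius. The centres remain at least $\delta\eps$ apart, while the radii are $O(\eps^2)$. For small $\eps$, the domains $\Omega^\eps_\lambda$ thus form a smooth family with constant area and perimeter. In particular, $\bs(\Omega^\eps_\lambda)$ is continuous in $\lambda$.

For small $\eps$, all the holes of $\Omega^\eps_\delta$ lie in $\{\abs z<\delta\}$. Let $L_\eps$ be their total perimeter, which tends to $2\pi(x-1)$. The function $\min\{1,\log\abs z/\log\delta\}$ has energy $2\pi/\log(1/\delta)$. It equals $1$ on the boundaries of the holes and $0$ on $\del\D$. After subtracting its boundary mean, the integral of its square over the boundary is $2\pi L_\eps/(2\pi+L_\eps)$. By \eqref{eq:rayleigh},
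\[
\bs(\Omega^\eps_\delta)\le\frac{(2\pi+L_\eps)^2}{L_\eps\log(1/\delta)}\longrightarrow\frac{2\pi x^2}{(x-1)\log(1/\delta)}<y .
\]
For small $\eps$, there is therefore some $\lambda\in(\delta,1)$ with $\bs(\Omega^\eps_\lambda)=y$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mixed}]
The functional equals $(4\pi)^{(\alpha-1)/2}x(\Omega)^{\alpha-1}\bs(\Omega)$, so Theorem~\ref{thm:main} gives its supremum. The strict inequality in that theorem shows that only a disc could attain it. However, \eqref{eq:small} gives $x^{\alpha-1}F(x)>2\pi$ for $x>1$ close to $1$, so the disc does not.
\end{proof}

\subsection{The limit of maximising sequences}

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
The hypotheses mean that $\sigma_1(\Omega_n)\to\sigma$.

\medskip\noindent
\textbf{Step 1}: The outer boundary.
Let $\Gamma_n$ be the outer boundary of $\Omega_n$, with length $L_n\ge2\pi$ and enclosed area $A_n\ge\pi$. By Theorem~\ref{thm:surface},
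\[
\bs(\Omega_n)\le F(2\pi x/L_n)\le F(x).
\]
Since $F$ is strictly increasing, $L_n\to2\pi$.

We argue as in Hurwitz's proof of the isoperimetric inequality. Parametrise $\Gamma_n$ counterclockwise and with constant speed by $\zeta_n(\theta)=\sum_{k\in\Z}c_{k,n}e^{ik\theta}$. After translating $\Omega_n$ and shifting the parameter, we may assume that $c_{0,n}=0$ and $c_{1,n}\ge0$. We have
\[
\sum_kk^2\abs{c_{k,n}}^2=\Big(\frac{L_n}{2\pi}\Big)^2\longrightarrow1
\qquad\text{and}\qquad
\sum_kk\abs{c_{k,n}}^2=\frac{A_n}\pi\ge1 .
\]
Since $k^2-k\ge k^2/2$ for $k\ne1$, it follows that $\zeta_n\to e^{i\theta}$ in $H^1$, and hence uniformly. In particular, the length measure of $\Gamma_n$ converges weakly to $\de s|_{\del\D}$, and $\Gamma_n$ encloses the origin for large $n$.

Let $\Psi_n$ be the conformal map from $\D$ onto the interior of $\Gamma_n$ with $\Psi_n(0)=0$ and $\Psi_n'(0)>0$. By Rad\'o's theorem \cite[Theorem 2.11]{Pommerenke}, uniform convergence of parametrised Jordan curves implies uniform convergence of the normalised conformal maps. Thus $\Psi_n$ converges to the identity uniformly on $\cD$.

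\medskip\noindent
\textbf{Step 2}: The limit measure.
Let $\mu^n$ be the length measure of $\del\Omega_n$, and let $\mu$ be the weak limit of a subsequence. Then $\mu$ is a measure on $\cD$ of mass $2\pi x$, and $\mu\ge\de s|_{\del\D}$. By Step 1, the measures $\widetilde\mu^n:=(\Psi_n^{-1})_*\mu^n$ converge to $\mu$ along the same subsequence.

We saw in Section~\ref{sec:upper} that $\sigma_1(\Omega_n)\widetilde\mu^n$ is admissible. We apply \eqref{eq:admissible} to a Lipschitz function $\phi$ minus its mean, and pass to the limit. This gives
\begin{equation}\label{eq:limitpoincare}
\sigma\Big(\int\phi^2\de\mu-\frac1{2\pi x}\Big(\int\phi\de\mu\Big)^2\Big)\le\int_\D\abs{\nabla\phi}^2\de A .
\end{equation}
Let $z\in\cD$ and $m=\mu(\{z\})$. There are logarithmic cut-off functions $0\le\phi\le1$ with $\phi(z)=1$, whose supports shrink to $z$ and whose energies tend to zero. Inserting them in \eqref{eq:limitpoincare} gives $m(1-m/(2\pi x))\le0$. Since $\mu\ge\de s|_{\del\D}$, we have $m<2\pi x$, and so $m=0$.

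Thus $\sigma\mu$ is admissible. It has total mass $F(x)$, and it gives mass at least $2\pi\sigma$ to $\del\D$. By the equality case of Proposition~\ref{prop:disc}, we have $\mu=(T_w)_*\mu_x$ for some $w\in\D$.

The restriction of $\mu$ to $\del\D$ is then $(T_w)_*\de s$. It has mass $2\pi$ and it dominates $\de s$, so it equals $\de s$. Its centre of mass is $T_w(0)=w$, so $w=0$ and $\mu=\mu_x$. This limit does not depend on the subsequence, and the whole sequence converges.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Brock}
F.~Brock.
An isoperimetric inequality for eigenvalues of the Stekloff problem.
\emph{Z. Angew. Math. Mech.}, 81(1):69--71, 2001.

\bibitem{CGGS}
B.~Colbois, A.~Girouard, C.~Gordon, and D.~Sher.
Some recent developments on the Steklov eigenvalue problem.
\emph{Rev. Mat. Complut.}, 37(1):1--161, 2024.

\bibitem{FS11}
A.~Fraser and R.~Schoen.
The first Steklov eigenvalue, conformal geometry, and minimal surfaces.
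\emph{Adv. Math.}, 226(5):4011--4030, 2011.

\bibitem{FS16}
A.~Fraser and R.~Schoen.
Sharp eigenvalue bounds and minimal surfaces in the ball.
\emph{Invent. Math.}, 203(3):823--890, 2016.

\bibitem{Gabard}
A.~Gabard.
Sur la repr\'esentation conforme des surfaces de Riemann \`a bord et une caract\'erisation des courbes s\'eparantes.
\emph{Comment. Math. Helv.}, 81(4):945--964, 2006.

\bibitem{GHL}
A.~Girouard, A.~Henrot, and J.~Lagac\'e.
From Steklov to Neumann via homogenisation.
\emph{Arch. Ration. Mech. Anal.}, 239(2):981--1023, 2021.

\bibitem{GKL}
A.~Girouard, M.~Karpukhin, and J.~Lagac\'e.
Continuity of eigenvalues and shape optimisation for Laplace and Steklov problems.
\emph{Geom. Funct. Anal.}, 31(3):513--561, 2021.

\bibitem{GL}
A.~Girouard and J.~Lagac\'e.
Large Steklov eigenvalues via homogenisation on manifolds.
\emph{Invent. Math.}, 226(3):1011--1056, 2021.

\bibitem{GP}
A.~Girouard and I.~Polterovich.
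Spectral geometry of the Steklov problem.
\emph{J. Spectr. Theory}, 7(2):321--359, 2017.

\bibitem{HM}
A.~Henrot and M.~Michetti.
A comparison between Neumann and Steklov eigenvalues.
\emph{J. Spectr. Theory}, 12(4), 2022. arXiv:2107.10075.

\bibitem{Hersch}
J.~Hersch.
Quatre propri\'et\'es isop\'erim\'etriques de membranes sph\'eriques homog\`enes.
\emph{C. R. Acad. Sci. Paris S\'er. A-B}, 270:A1645--A1648, 1970.

\bibitem{KM}
M.~Karpukhin and A.~M\'etras.
Laplace and Steklov extremal metrics via $n$-harmonic maps.
\emph{J. Geom. Anal.}, 32, 2022. arXiv:2103.15204.

\bibitem{KS2}
M.~Karpukhin and D.~Stern.
From Steklov to Laplace: free boundary minimal surfaces with many boundary components.
\emph{Duke Math. J.}, 173, 2024.

\bibitem{KS1}
M.~Karpukhin and D.~Stern.
Min-max harmonic maps and a new characterization of conformal eigenvalues.
\emph{J. Eur. Math. Soc.}, 26, 2024.

\bibitem{Kokarev}
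G.~Kokarev.
Variational aspects of Laplace eigenvalues on Riemannian surfaces.
\emph{Adv. Math.}, 258:191--239, 2014.

\bibitem{Nadirashvili}
N.~Nadirashvili.
Berger's isoperimetric problem and minimal immersions of surfaces.
\emph{Geom. Funct. Anal.}, 6(5):877--897, 1996.

\bibitem{Pommerenke}
Ch.~Pommerenke.
\emph{Boundary behaviour of conformal maps}, volume 299 of \emph{Grundlehren der mathematischen Wissenschaften}.
Springer-Verlag, Berlin, 1992.

\bibitem{Vinokurov}
D.~Vinokurov.
Geometric bounds for Steklov and weighted Neumann eigenvalues on Euclidean domains.
Preprint, arXiv:2604.03418, 2026.

\bibitem{Weinstock}
R.~Weinstock.
Inequalities for a classical eigenvalue problem.
\emph{J. Rational Mech. Anal.}, 3:745--753, 1954.

\end{thebibliography}

\end{document}
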